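\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Cz}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\diam}{diam}

\title{Uniformization of Poincar\'e duality pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
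We prove that an atoroidal oriented Poincar\'e duality pair of dimension $3$ comes from a compact $3$-manifold as soon as one of its boundary surfaces has genus at least $2$. Duality in $\ell^2$-cohomology gives a Hodge decomposition on the boundary, and from it we obtain a meromorphic function which exhibits the group as a Kleinian group. It follows that Wall's conjecture holds for oriented $3$-dimensional Poincar\'e duality groups which contain no $\Zz^2$ and split over a surface group. The groups are not assumed to be hyperbolic, residually finite or finitely presented.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be a group and $\cS=(S_1,\dots,S_m)$ a non-empty finite family of subgroups. Let $\Delta$ be the kernel of the augmentation $\bigoplus_j\Zz[G/S_j]\to\Zz$, and put
\[ H^k(G,\cS;M)=\Ext_G^{k-1}(\Delta,M),\qquad H_k(G,\cS;M)=\Tor^G_{k-1}(\Delta,M).\]
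Following Bieri and Eckmann \cite{BE}, one calls $(G,\cS)$ an \emph{oriented $PD_3$ pair} if the cap product with some class in $H_3(G,\cS;\Zz)$ gives isomorphisms
\begin{equation}\label{pd}
H^k(G;M)\cong H_{3-k}(G,\cS;M),\qquad H^k(G,\cS;M)\cong H_{3-k}(G;M)
\end{equation}
for all $k$ and all modules $M$. Oriented $PD_3$ groups are defined in the same way without $\cS$. For such a pair, $G$ is torsion-free of type $FP$, the $S_j$ are oriented $PD_2$ groups, and duality is compatible up to sign with the long exact sequences of the pair \cite{BE}. By \cite{EM,EL}, each $S_j$ is the fundamental group of a closed oriented aspherical surface $\Sigma_j$. The pair is \emph{atoroidal} if every subgroup $\Zz^2$ of $G$ is conjugate into some $S_j$.

Compact oriented aspherical $3$-manifolds with incompressible boundary give examples, and Wall's conjecture in dimension $3$ predicts that there are no others, see \cite{Wa}. A counterexample in dimension $4$ has recently been announced \cite{OA}. In dimension $3$, the positive results known to us start from additional structure. This can be a suitable normal subgroup \cite{Hi,Bo3}, or a residual property which produces one \cite{FIK}. It can also be Gromov hyperbolicity, combined with a cubulation or with a boundary of conformal dimension less than $2$ \cite{Ma,Ha}. We show that a single boundary surface of higher genus is enough.

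Throughout, homology without coefficients is integral. A \emph{Kleinian group} is a discrete subgroup $K$ of $PSL_2(\Cz)$, and $\Omega(K)\subset\Ch$ is its domain of discontinuity.

\begin{theorem}\label{main}
Let $(G,\cS)$ be an atoroidal oriented $PD_3$ pair such that some $\Sigma_j$ has genus at least $2$. Then $G$ is the fundamental group of a compact aspherical $3$-manifold with incompressible boundary, whose boundary components correspond bijectively to $S_1,\dots,S_m$. Moreover, $G$ is isomorphic to a geometrically finite Kleinian group, which is convex cocompact if no $\Sigma_j$ is a torus.
\end{theorem}

For groups without boundary, this settles the atoroidal Haken case of the conjecture.

\begin{theorem}\label{haken}
Let $\Gamma$ be an oriented $PD_3$ group which contains no $\Zz^2$. If $\Gamma$ is a non-trivial amalgamated product or an HNN extension over the fundamental group of a closed orientable aspherical surface, then $\Gamma$ is the fundamental group of a closed hyperbolic $3$-manifold.
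\end{theorem}

Theorem \ref{main} also yields the torsion-free case of a conjecture of Kapovich and Kleiner (Corollary \ref{carpet}). That statement is implied by Cannon's conjecture \cite{KK}. As far as we know our two theorems are not, since in them negative curvature is part of the conclusion. We have nothing to say about pairs bounded only by tori, or about $PD_3$ groups for which no splitting is given.

Our starting point is the method of Collins, H\"artel and Thom \cite{CHT}. They evaluate a finite self-dual resolution of the trivial module on the regular representation, where duality matches the $\ell^2$ Betti numbers in pairs. For their quantum groups this leads to a vanishing theorem. The resolution attached to a pair is self-dual only up to its boundary, and the same computation shows that exactly half of the $\ell^2$-cohomology of the boundary extends to $G$. (For manifolds, the corresponding Betti numbers were computed in \cite{LL}.) We use this half as a replacement for the exact forms on a sphere which has yet to be constructed.

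The proof has three parts. In sections \ref{duality} and \ref{kleinian} we turn duality into a Hodge decomposition, and obtain a Kleinian subgroup $K$ of $G$ by the method of orthogonal projection \cite{AS}. For a surface times an interval, this is the Hilbert space view of conformal welding, compare \cite{NS}. In sections \ref{compact} and \ref{cut} we compactify the lifted boundary and study the cut points of the resulting space. Finally, in section \ref{end} we show that only tori can prevent $K$ from being all of $G$.

\section{Poincar\'e duality and a Hodge decomposition}\label{duality}

From now on $(G,\cS)$ is an oriented $PD_3$ pair. We do not assume that it is atoroidal until the very end. On each $\Sigma_j$ we fix a complex structure inducing the boundary orientation, a conformal metric and a smooth triangulation. Put
\[ \Omega=\bigsqcup_j G\times_{S_j}\widetilde\Sigma_j .\]
The group $G$ acts freely, properly and cocompactly on this Riemann surface. We call the components of $\Omega$ \emph{sheets}. They are simply connected, and they form the $G$-set $\cD=\bigsqcup_j G/S_j$.

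Let $V$ be the set of vertices of $\Omega$, and fix $o\in V$. Give $V$ a $G$-invariant word metric, and let $X$ be the $2$-skeleton of its Rips complex. This is a locally finite complex with a free cocompact action. We take the Rips parameter so large that $X$ contains $\Omega$, is connected, stays connected when a vertex is removed, and has $H_1(X)=0$. The last condition can be met because $G$ is of type $FP_2$.

We begin with the consequences of \eqref{pd} for permutation modules.

\begin{lemma}\label{degree}
Let $K\leq G$. Suppose that a non-zero integral combination of compact components of $K\backslash\Omega$ vanishes in $H_2(K)$. Then every component of $K\backslash\Omega$ is compact and occurs in the combination.
\end{lemma}

To see this, let $M=\Zz[G/K]$. Then $H_2(K\backslash\Omega)=\bigoplus_jH_2(S_j;M)\cong\bigoplus_jM^{S_j}$, and a compact component corresponds to the sum of a finite $S_j$-orbit. The kernel of the map to $H_2(G;M)=H_2(K)$ is the image of $H_3(G,\cS;M)\cong M^G$, embedded diagonally. A non-zero element of $M^G$ involves every coset, and the lemma follows.

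\begin{lemma}\label{cochains}
\begin{enumerate}
\item For $P\leq G$ we have $\Hom_G(\Delta,\Zz[G/P])\cong H_2(P)$.
\item A finitely supported integral $1$-cocycle on $X$ which vanishes on $\Omega$ is zero.
\item Let $\alpha$ be an integral $1$-cochain on $X$ such that $d\alpha$ is finitely supported and vanishes on $\Omega$. Then $d\alpha=d\beta$, where $\beta$ is finitely supported and vanishes on $\Omega$.
\end{enumerate}
\end{lemma}

Assertion (1) is the second isomorphism of \eqref{pd} for $k=1$. Since $H_1(X,\Omega)=\Delta$, we have a finite free presentation
\[ C_2(X,\Omega)\to C_1(X,\Omega)\to\Delta\to0,\]
and finitely supported relative cochains are the same as $G$-maps to $\Zz G$. So (2) is the case $P=1$ of (1). In (3), let $z$ be a $2$-chain with boundary in $\Omega$. Then $\partial z=\partial z'$ for a $2$-chain $z'$ of $\Omega$, whence $d\alpha(z)=d\alpha(z')=0$. Thus $d\alpha$ defines a class in $\Ext^1_G(\Delta,\Zz G)\cong H_1(G;\Zz G)=0$, which gives $\beta$.

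\medskip

We turn to the regular representation. A function $f\colon V\to\Rz$ is \emph{Dirichlet} if $df$ is square summable over the edges of $X$. We write $\tilde f$ for its piecewise linear extension to $\Omega$. Let $\cA$ be the space of bounded, locally Lipschitz functions $u\colon\Omega\to\Rz$ such that $u|_V$ is Dirichlet and the Lipschitz constants of $u$ on the triangles of $\Omega$ are square summable. This is a $G$-invariant algebra containing $C_c^\infty(\Omega)$. Any Lipschitz function of finitely many elements of $\cA$ is again in $\cA$. Note that the edges of $X$ tie together the values of $u$ on different sheets.

Let $L^2\Lambda^1(\Omega)$ be the Hilbert space of square integrable $1$-forms, let $*$ be the Hodge star, and let $E\subset L^2\Lambda^1(\Omega)$ be the closure of $d\cA$.

\begin{proposition}\label{hodge}
There is an orthogonal decomposition
\[ L^2\Lambda^1(\Omega)=E\oplus *E.\]
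\end{proposition}

Let $E_0$ be the closure of $dC_c^\infty(\Omega)$ and let $\mathbf H$ be the space of harmonic forms in $L^2\Lambda^1(\Omega)$, so that $L^2\Lambda^1(\Omega)=E_0\oplus\mathbf H\oplus *E_0$. By the $L^2$ de Rham theorem \cite{Do}, $\mathbf H$ is the reduced cohomology $\bigoplus_j\bar H^1(S_j;\ell^2G)$, and the cup product pairing is $\int_\Omega a\wedge b$. Consider
\[ \bar H^1(G;\ell^2G)\xrightarrow{\ r\ }\mathbf H\xrightarrow{\ \delta\ }\bar H^2(G,\cS;\ell^2G).\]
All the resolutions involved can be taken finitely generated projective, so the cochain modules have finite von Neumann dimension. For such complexes the reduced long exact sequence is weakly exact, by a theorem of Cheeger and Gromov \cite[Theorem 1.21]{Lu}. That is, $\ker\delta$ is the closure $\mathbf L$ of the image of $r$.

The isomorphisms \eqref{pd} come from chain homotopy equivalences of these resolutions, so they hold for reduced groups. They identify $\delta(a)$, up to sign, with the image of $a\cap\sum_j[\Sigma_j]$ in $\bar H_1(G;\ell^2G)$. This last space is dual to $\bar H^1(G;\ell^2G)$. Hence $\delta(a)=0$ if and only if $\int_\Omega a\wedge r(b)=0$ for all $b$. In other words, $\mathbf L$ is the orthogonal complement of $*\mathbf L$ in $\mathbf H$.

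It remains to see that $E=E_0\oplus\mathbf L$. As $H_1(X)=0$, the classes in $\bar H^1(G;\ell^2G)$ are represented by the cochains $df$ with $f$ Dirichlet, and $r[df]$ is the harmonic part of $d\tilde f$. The map $df\mapsto d\tilde f$ is bounded, and truncation shows that bounded Dirichlet functions are dense. So $E_0\oplus\mathbf L\subset E$. Conversely, if $u\in\cA$ and $f=u|_V$, then $u-\tilde f$ and its differential are square integrable. Since $\Omega$ is complete, $d(u-\tilde f)\in E_0$. This proves Proposition \ref{hodge}.

\section{Construction of the Kleinian group}\label{kleinian}

On each sheet $D$ choose a smooth probability measure $m_D$ of compact support. We call $D$ and $D'$ \emph{equivalent} if there is a constant $C$ with
\begin{equation}\label{equiv}
|m_D(u)-m_{D'}(u)|\leq C\,\|du\|_{L^2(\Omega)}\qquad(u\in\cA).
\end{equation}
This is a finiteness condition in the spirit of transboundary extremal length \cite{Sc}. By the Poincar\'e inequality it does not depend on the measures, so the relation is $G$-invariant. Let $U\subset\Omega$ be the union of an equivalence class and let $K\leq G$ be its stabilizer. Translates of $U$ are equal or disjoint. Hence $K$ contains the stabilizer of each sheet of $U$, and $K\backslash U$ is a union of some of the $\Sigma_j$.

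\begin{lemma}\label{indicator}
There are $\chi_n\in\cA$ with $0\leq\chi_n\leq1$, such that $\|d\chi_n\|_{L^2(\Omega)}\to0$ and $\chi_n\to1_U$ in $L^2_{\rm loc}$.
\end{lemma}

Let $D\subset U$ and $D'\not\subset U$. Since \eqref{equiv} fails, there are $u_n\in\cA$ with $m_D(u_n)=1$, $m_{D'}(u_n)=0$ and $\|du_n\|\to0$. By \eqref{equiv} and the Poincar\'e inequality, $u_n$ tends locally in $L^2$ to $1$ on $U$ and to $0$ on $D'$. We truncate these functions to $[0,1]$, multiply them over finitely many $D'$, and take a diagonal sequence. This proves the lemma.

\medskip

For $u\in\cA$ we get $d(\chi_nu)\to1_Udu$ in $L^2$. This has two consequences. First, for sheets of $U$, inequality \eqref{equiv} holds with $\|du\|_{L^2(U)}$ on the right. So the completion of $\cA|_U$ for this seminorm is a space $W\subset W^{1,2}_{\rm loc}(U)$ of functions, in which $du=0$ only if $u$ is constant on the whole of $U$. Second, multiplication by $1_U$ preserves $E$, so Proposition \ref{hodge} gives
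\begin{equation}\label{hodgeU}
L^2\Lambda^1(U)=dW\oplus*dW .
\end{equation}
We now allow complex values. The space $W$ is $K$-invariant and contains the compactly supported $W^{1,2}$ functions. By dominated convergence, $\varphi\circ w\in W$ whenever $w\in W$ and $\varphi\in C^\infty(\Ch)$.

The $(0,1)$-part of $du+*dv$ is $\bar\partial(u+iv)$. By \eqref{hodgeU}, every square integrable $(0,1)$-form is therefore $\bar\partial w$ for some $w\in W$. If $w\in W$ is holomorphic, then $*dw=-i\,dw$, so $dw$ lies in both summands of \eqref{hodgeU} and $w$ is constant.

\begin{theorem}\label{uniform}
There are a holomorphic embedding $F\colon U\to\Ch$ and an isomorphism of $K$ with a Kleinian group such that $F$ is equivariant. The image $F(U)$ equals $\Omega(K)$ and has full measure. The functions $\varphi\circ F$ with $\varphi\in C^\infty(\Ch)$ form a dense subspace of $W$.
\end{theorem}

Choose $p\in U$, a coordinate $z$ centred at $p$, and a smooth cut-off function $\psi$ equal to $1$ near $p$. Solve $\bar\partial w=z^{-1}\bar\partial\psi$ with $w\in W$, and put $F=\psi/z-w$. By Weyl's lemma $F$ is meromorphic, with a simple pole at $p$ and no other pole. For $\varphi\in C^\infty(\Ch)$, the function $\varphi\circ F$ is smooth and agrees with $\varphi\circ(-w)$ off a compact set. Hence it lies in $W$.

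Let $n(\zeta)$ be the number of preimages of $\zeta\in\Ch$. This function is integrable on the sphere, because $F$ has finite spherical area. Since $dW\perp*dW$, we have
\[ \int_{\Ch} n\;d\varphi_1\wedge d\varphi_2=\int_Ud(\varphi_1\circ F)\wedge d(\varphi_2\circ F)=0\]
for all smooth $\varphi_1,\varphi_2$. The forms $d\varphi_1\wedge d\varphi_2$ span the exact $2$-forms, so $n$ is almost everywhere constant. Let $B$ be a neighbourhood of $p$ on which $F$ is injective. Then $\int_{U\setminus B}|dF|^2<\infty$, so $n-1$ is integrable for the Euclidean area on the neighbourhood $F(B)$ of $\infty$. Therefore $n=1$ almost everywhere. In particular,
\begin{equation}\label{isom}
\|d(\varphi\circ F)\|_{L^2(U)}=\|d\varphi\|_{L^2(\Ch)} .
\end{equation}

Suppose that $F$ takes a constant value $\zeta$ on a sheet $D'\subset U$, and let $D$ be the sheet of $p$. Points have zero capacity, so there are smooth $\varphi\colon\Ch\to[0,1]$ with $\varphi(\zeta)=1$, with arbitrarily small support and with arbitrarily small energy. The functions $\varphi\circ F$ then violate \eqref{equiv}. So $F$ is an open map, and $n=1$ forces it to be injective with image of full measure.

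By the Hodge decomposition on the sphere, the forms $d(\varphi\circ F)$ and $*d(\varphi\circ F)$ span a dense subspace of $L^2\Lambda^1(U)$. Comparing with \eqref{hodgeU}, we see that the $\varphi\circ F$ are dense in $W$.

Let $1\neq g\in K$ and $q=g^{-1}p$. Both $F\circ g$ and $1/(F-F(q))$ have a simple pole at $q$ and no other pole, and both agree with an element of $W$ off a compact set. A suitable linear combination is holomorphic and lies in $W$, so it is constant. Thus $F\circ g$ is a M\"obius function of $F$, and we obtain a homomorphism $K\to PSL_2(\Cz)$. It is injective with discrete image, since $K$ acts freely and properly on the open set $F(U)$. Finally, $F(U)$ is closed in $\Omega(K)$ by cocompactness, and it is dense, so it equals $\Omega(K)$. This proves Theorem \ref{uniform}.

\section{A compactification of $\Omega$}\label{compact}

At this point we do not know that $K$ is finitely generated. To compare it with $G$ we need to understand when two sheets are inequivalent, and we do so in a compactification built from level sets of Dirichlet functions. The level sets are used like Dunwoody's tracks \cite{Du}, see also \cite{Ka}. Estimate \eqref{behr} below has the form of Behrstock's inequality \cite{Be}.

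A set of vertices is \emph{connected} if it spans a connected subgraph of $X$. We call a Dirichlet function $f\colon V\to[0,1]$ \emph{monotone} if it takes the values $0$ and $1$ at the ends of some edge, its \emph{base edge}, and if $\{f<s\}$ and $\{f>s\}$ are connected for all $s\in(0,1)$. It is enough to check this for $s\notin f(V)$. For such $s$, the edges joining these two sets form a graph $\tau_s(f)$, which we call a \emph{wall}.

Walls of monotone functions are connected. Indeed, the restriction of $d1_{\{f>s\}}$ to a component of the wall is a cocycle. It is thus the coboundary of a function, which must be constant on both $\{f<s\}$ and $\{f>s\}$. So the component is the whole wall.

\begin{lemma}\label{monotone}
The monotone functions span a dense subspace of the Dirichlet functions modulo constants.
\end{lemma}

It suffices to show that a non-constant Dirichlet function $u$ is not orthogonal to all of them. We may assume that $u(a)=0$ and $u(b)=1$ for some edge $ab$. For $0<s<1$, let $B_s$ be the component of $b$ in $\{u>s\}$, and let $A_s$ be the component of $a$ in $V\setminus B_s$. The sets $A_s$ increase with $s$ and have connected complements. Let $f(x)$ be the Lebesgue measure of $\{s:x\notin A_s\}$. Then $f(a)=0$, $f(b)=1$, and $\{f<s\}=A_s$ for $s\notin f(V)$. If $xy$ is an edge with $x\in A_s$ and $y\notin A_s$, then $y\in B_s$, so $u(x)\leq s<u(y)$. Hence $|df|^2\leq df\cdot du$ on every edge. It follows that $f$ is monotone and that $\langle df,du\rangle\geq1$, as required.

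\medskip

Fix a countable $G$-invariant family $\cF=\{f_1,f_2,\dots\}$ of monotone functions with dense span, containing the indicator function of each vertex.

\begin{proposition}\label{Y}
There is a compact connected metric space $(Y,\rho)$ containing $\Omega$ as a dense open subset, to which the action of $G$ extends, with the following properties.
\begin{enumerate}
\item[(a)] The numbers $\rho(x,y)$ are square summable over the edges $xy$ of $X$. For compact $C\subset\Omega$ we have $\diam gC\to0$ as $g\to\infty$.
\item[(b)] Vertices at distance less than $r$ lie in a connected set of vertices of diameter less than $r$.
\item[(c)] For every $\eta>0$, all $g$ outside a finite set satisfy
\[ \min\{\rho(y,g^{-1}o),\ \rho(gy,go)\}\leq\eta\qquad\text{for all }y\in Y.\]
\item[(d)] For $f\in\cF$, the function $\tilde f$ extends continuously to $Y$.
\end{enumerate}
\end{proposition}

For $x,y\in V$ put
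\[ \rho_0(x,y)=\sum_i2^{-i}\,\|df_i\|^{-1}\,|f_i(x)-f_i(y)| ,\]
noting that $\|df_i\|\geq1$. Let $\rho(x,y)$ be the infimum of the $\rho_0$-diameters of connected sets containing $x$ and $y$. This is a metric satisfying (b), and a connected set has the same diameter for $\rho$ and for $\rho_0$. Each $f_i$ and each $g\in G$ is uniformly continuous for $\rho$. The edge lengths $\ell(xy)=\rho(x,y)$ are positive and square summable. In particular $\rho(gx,gy)\to0$ as $g\to\infty$, for any two vertices $x,y$.

We claim that $(V,\rho)$ is totally bounded. We have
\begin{equation}\label{coarea}
\int_0^1\sum_{e\in\tau_s(f)}\ell(e)\,ds=\sum_e|df(e)|\,\ell(e)<\infty ,
\end{equation}
so almost every wall of $f\in\cF$ has finite total length. Such a wall is totally bounded, being connected and locally finite. Given $\eps>0$, we can choose finitely many of these walls so that every path using none of their edges has $\rho_0$-diameter less than $\eps$. Every vertex is joined to one of the chosen walls by such a path, and the claim follows.

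Let $V\sqcup Z$ be the completion. Its vertices are isolated, so $Z$ is compact. We prove (c) for $y\in V$ in two steps. First, let $f,f'\in\cF$ and $\eta>0$. We show that for $g$ outside a finite set
\begin{equation}\label{behr}
\min\{|f(y)-f(g^{-1}o)|,\ |f'(gy)-f'(go)|\}\leq\eta\qquad(y\in V).
\end{equation}
Let $e$ and $e'$ be the base edges. The function $f''=f'\circ g$ is monotone, with base edge $g^{-1}e'$. For $g$ outside a finite set, $f$ is within $\eta/2$ of $f(g^{-1}o)$ on $g^{-1}e'$, and $f''$ is within $\eta/2$ of $f''(o)$ on $e$. Suppose that $y$ violates \eqref{behr}. Then there are intervals $I,J$ of length $\eta/2$ such that, for almost all $s\in I$ and $t\in J$, the wall $\tau_s(f)$ separates $y$ from $g^{-1}e'$ and the wall $\tau_t(f'')$ separates $y$ from $e$.

These two walls have a common vertex. Otherwise $\tau_s(f)$, which is connected and contains $e$, would miss the side of $\tau_t(f'')$ containing $y$. But that side is connected and contains both $y$ and an end of $g^{-1}e'$. Writing $\mu_f(x)$ for the sum of $|df|$ over the edges at $x$, we conclude that
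\[ \eta^2/4\leq\sum_{x\in V}\mu_f(x)\,\mu_{f'}(gx).\]
As $\mu_f,\mu_{f'}\in\ell^2(V)$, the right side tends to $0$ when $g\to\infty$. This proves \eqref{behr}.

For the second step, choose $n$ with $2^{-n}<\eta$, and a finite connected set $T$ containing $o$ and the base edges of $f_1,\dots,f_n$. For $x\in V$ let
\[ N(x)=T\cup\{y\in V:\ |f_i(y)-f_i(x)|>\eta\text{ for some }i\leq n\}.\]
By monotonicity $N(x)$ is connected, and its complement has $\rho_0$-diameter at most $3\eta$. For $g$ outside a finite set, $gT$ misses $N(go)$ and $g^{-1}T$ misses $N(g^{-1}o)$. Together with \eqref{behr}, this shows that $N(g^{-1}o)$ and $g^{-1}N(go)$ are disjoint. Let $C$ be the component of $V\setminus N(g^{-1}o)$ which contains $g^{-1}N(go)$. It contains $g^{-1}o$ and has diameter at most $3\eta$. The set $g(V\setminus C)$ is connected, contains $go$ and misses $N(go)$, so it also has diameter at most $3\eta$. This is (c) for vertices, with $3\eta$ in place of $\eta$.

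Now embed $V\sqcup Z$ isometrically in a Banach space as a linearly independent set, and extend the embedding affinely over the triangles of $\Omega$. This defines $Y=\Omega\sqcup Z$. The diameters of the triangles tend to $0$ at infinity. Hence $Y$ is compact, $G$ acts by homeomorphisms, and (a), (c), (d) pass from $V$ to $Y$. Finally, a continuous function $Y\to\Zz$ is uniformly continuous, so its coboundary on $X$ is finitely supported. This coboundary vanishes on $\Omega$, so the function is constant by Lemma \ref{cochains}(2). Thus $Y$ is connected, and Proposition \ref{Y} is proved.

\medskip

Property (c) says that $G$ acts on $Y$ as a convergence group. We call $y\in Y$ \emph{tame} if $\rho(gy,go)\to0$ as $g\to\infty$. Tameness is $G$-invariant, and the points of $\Omega$ are tame. If $y$ is tame, then $go\to y$ as $g\to\infty$ in the stabilizer of $y$. So a non-trivial element of $G$ fixes at most one tame point.

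By (c), a point which is not tame is a conical limit point. In a convergence group, a parabolic fixed point is never conical, and the stabilizer of a loxodromic fixed point is virtually cyclic \cite{Tu1,Tu2,Bo1}. Since $G$ is torsion-free, we obtain:
\begin{equation}\label{tame}
\text{every point of $Y$ with non-cyclic stabilizer is tame.}
\end{equation}

\section{Cut points and local connectivity}\label{cut}

\subsection{Finiteness of cut points}
A \emph{side} of $c\in Y$ is a non-empty proper clopen subset $O$ of $Y\setminus\{c\}$. A \emph{cut point} is a point which has a side, and $c$ \emph{separates} two points of $Y\setminus\{c\}$ if some side contains just one of them. Cut points lie in $Z$, so it makes sense to say that they separate two sheets. Every side contains a sheet.

We use the following elementary facts \cite{Wh,Bo2}. For a side $O$ of $c$, the closure $\bar O=O\cup\{c\}$ is connected. Suppose that $c\neq c'$ both separate $y$ from $y'$, and let $O,O'$ be sides of $c,c'$ containing $y$ but not $y'$. Then $\bar O\subset O'$ or $\bar O'\subset O$. This orders the points separating $y$ from $y'$ linearly. A point separating two members of this chain, with $y$ and $y'$ included, belongs to the chain and lies between them.

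For a cut point $c$ and a sheet $D$, the \emph{direction} of $D$ at $c$ is the set of sheets which $c$ does not separate from $D$. Two subsets of $\cD$ are \emph{nested} if one of them, or its complement, is disjoint from the other or from its complement. Sides of distinct points are nested as sets of sheets, and nestedness passes to pointwise limits. Hence any two directions are nested.

A \emph{cut system} is a $G$-invariant family $\cH$ of pairwise nested, non-empty proper subsets of $\cD$, which is stable under complements and contains every non-empty proper pointwise limit of its members. Its \emph{blocks} are the classes of sheets which no member separates. Let $v$ be a block and $L$ its stabilizer. The members which miss $v$ and contain a given sheet outside $v$ form a chain, whose union is a member. So $\cD\setminus v$ is partitioned into maximal members missing $v$, which we call the \emph{branches} at $v$. Let $\Sigma_v$ be the quotient by $L$ of the union of the sheets in $v$. It is a union of some of the $\Sigma_j$.

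\begin{lemma}\label{transfer}
Suppose that no non-trivial element of $L$ fixes two branches at $v$. Then $[\Sigma_v]\in H_2(L)$ is a sum of classes coming from the stabilizers in $L$ of branches.
\end{lemma}

Let $\cP$ be the $L$-set consisting of the branches and of the vertices lying on sheets of $v$, and let $\pi\colon V\to\cP$ be the obvious map. Write $C_*(V)$ and $C_*(\cP)$ for the oriented chain complexes of the full simplices on these sets, in which a simplex with a repeated vertex is zero. As $G$ is torsion-free, $C_*(V)$ is a free resolution of $\Zz$. By the hypothesis, $C_{\geq1}(\cP)$ is a free resolution over $L$ of $\Delta_\cP=\ker(\Zz\cP\to\Zz)$.

For a simplex $\sigma$ of $C_*(V)$ of dimension at least $2$, we put
\[ t(\sigma)=\sum_{Lg\in L\backslash G}\pi(g\sigma)\ \in\ C_*(\cP)_L .\]
This sum is finite. Indeed, fix three vertices of $\sigma$. If $\pi(g\sigma)\neq0$, then either the block $g^{-1}v$ contains one of their sheets, or they lie in three distinct branches at $g^{-1}v$. The latter cannot happen for two different blocks. For among a member of $\cH$ separating these blocks and its complement, one contains two of the three sheets, and it lies in a branch at one of the blocks.

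So $t$ is defined on $C_*(V)_G$ in degrees $2$ and $3$, and commutes with the boundary map between them. Let $z$ be the sum of the fundamental cycles of the triangulated surfaces $\Sigma_j$. It is a boundary, because $\sum_j[\Sigma_j]=0$ in $H_2(G)$. Hence $t(z)$ is a boundary. Triangles on sheets outside $v$ are killed by $\pi$, so $t(z)$ represents the image of $[\Sigma_v]$ in $H_1(L;\Delta_\cP)$. The lemma now follows from the exact sequence
\[ H_2(L;\Zz\cP)\to H_2(L)\to H_1(L;\Delta_\cP).\]

\begin{proposition}\label{discrete}
Any two sheets are separated by only finitely many points. If $c$ is a cut point and $A$ is a direction at $c$, then the stabilizer of $(c,A)$ is not cyclic. In particular, cut points are tame.
\end{proposition}

Let $\cH$ consist of the non-empty proper subsets of $\cD$ which are pointwise limits of sides $O_n$ of pairwise distinct points $c_n$. This is a cut system, and it is non-empty if the first assertion fails.

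We claim that every $A\in\cH$ has trivial stabilizer. Choose $D\in A$ and $D'\notin A$. After passing to a subsequence, and to complements if necessary, we may assume that $D\subset O_1$ and $\bar O_n\subset O_{n+1}$. Then $A$ is the increasing union of the directions $A_n$ of $D$ at $c_n$. Suppose that $gA=A$ with $g\neq1$. For large $n$, both $A_n$ and $gA_n$ contain $D$ and miss $D'$, so one contains the other. Replacing $g$ by its inverse if necessary, we have $gA_n\subset A_n$. For all $k\geq0$, the sheet $g^kD$ then lies in $\bar O_n$, while $g^kD'$ lies in $Y\setminus O_{n+1}$. These compact sets are disjoint, which contradicts Proposition \ref{Y}(a).

Lemma \ref{transfer} now gives $[\Sigma_v]=0$ in $H_2(L)$ for any block $v$. By Lemma \ref{degree} we get $v=\cD$, so $\cH$ is empty. This is the first assertion.

Let $P$ be the stabilizer of $(c,A)$. By what we have just shown,
\[ D-D'\ \mapsto\ \sum_{gP\in G/P}\bigl(1_{gA}(D)-1_{gA}(D')\bigr)\,gP\]
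is a well-defined non-zero $G$-map $\Delta\to\Zz[G/P]$. So $H_2(P)\neq0$ by Lemma \ref{cochains}(1), and $P$ is not cyclic. Together with \eqref{tame}, this proves Proposition \ref{discrete}.

\subsection{Local connectivity}
We write $B(z,r)$ for open balls in $Y$. By a \emph{colouring} we mean an arbitrary function $Y\to\{0,1\}$.

\begin{proposition}\label{lc}
For $z\in Y$ and $r>0$ there is $\delta>0$ such that every colouring which is locally constant on $B(z,r)$ is constant on $B(z,\delta)$.
\end{proposition}

This is clear for $z\in\Omega$. For $z\in Z$ we follow the idea of Bestvina and Mess \cite{BM} of pushing a failure of connectivity out to infinity. Local connectivity in the presence of cut points is known for relatively hyperbolic groups \cite{DH}. Here no hyperbolic space is given, and Lemma \ref{chains} takes its place.

Choose an equivariant map $\kappa\colon V\to G$ with $\kappa(o)=1$, and let $R$ be the finite set of elements $\kappa(a)^{-1}\kappa(b)$ with $ab$ an edge of $X$. Let $Q\subset\Omega$ be a finite set which contains $Ro$ and meets a sheet in each $G$-orbit. For each $q\in Q\setminus\{o\}$, list $o$, then the finitely many points separating $o$ from $q$ in their order, and then $q$. We call two consecutive points of such a list a \emph{link}. No point separates the two ends of a link.

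To each link we attach a finite set $\Xi$, to which each end $\xi$ contributes as follows. Let $\xi'$ be the other end.
\begin{itemize}
\item If $\xi\in\Omega$, it contributes $\xi$ and two further points of the same sheet.
\item If $\xi$ is a cut point, it does not separate $\xi'$ from one of $o,q$. Proposition \ref{discrete} gives $h\neq1$ which fixes $\xi$ and the corresponding direction. Then $\xi$ contributes the four distinct points $\xi',h\xi',h^2\xi',h^3\xi'$.
\end{itemize}
All points of $\Xi$ are tame. In the second case, no point separates $h^k\xi'$ from $\xi$, so only $\xi$ could separate $h^k\xi'$ from $\xi'$, and the choice of $h$ excludes this. Thus no element of $\Xi$ is separated from either end of the link. Since any given point differs from one of the ends, it follows that
\begin{equation}\label{insep}
\text{no point of $Y$ separates two points of $\Xi$.}
\end{equation}

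Given a colouring $\phi$, we call $x\in G$ \emph{good} if for every link, $\phi$ is constant on $x\Xi$ with at most one exception. Otherwise $x$ is \emph{bad}. If $\phi$ is constant near $z\in Z$, then tameness shows that every $x$ with $xo$ close enough to $z$ is good. The next lemma is a uniform converse.

\begin{lemma}\label{good}
For $z\in Z$ and $r>0$ there is $\delta>0$ with the following property. If $\phi$ is locally constant on $B(z,r)$ and every $x$ with $xo\in B(z,r)$ is good, then $\phi$ is constant on $B(z,\delta)$.
\end{lemma}

In this proof, ``close'' depends on $z$ and $r$ but not on $\phi$. Fix a link with ends $\xi,\xi'$, and for good $x$ let $\nu(x)$ be the majority colour on $x\Xi$. We claim that $\nu(x)=\phi(x\xi)$ when $xo$ is close to $z$. If $\xi\in\Omega$, its three points lie on an arc whose $x$-translate is contained in $B(z,r)$, and the claim follows.

Suppose that $\xi$ is a cut point. The set $T=\{g:\rho(g\xi,go)\geq r/4\}$ is finite, so there are only finitely many $x$ for which both rays $(xh^n)_{n\geq0}$ and $(xh^{-n})_{n\geq0}$ meet $T$. If $xo$ is close to $z$, one of these rays, say $(x_n)$, therefore avoids $T$. The points $x_no$ stay within $r/4$ of $x_n\xi=x\xi$, and hence in $B(z,r)$. So all $x_n$ are good. Consecutive sets $x_n\Xi$ share three points, so $\nu(x_n)$ is independent of $n$. By tameness these sets converge to $x\xi\in B(z,r)$, and the claim follows.

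Applying the claim to both ends of each link, we see that $\phi$ is constant on $xQ\cup\{xo\}$ when $xo$ is close to $z$. By Proposition \ref{Y}(a),(b), any two points of $Go$ which are close enough to $z$ are joined by a sequence of steps $xo\mapsto xso$, $s\in R$, which stays close to $z$. So $\phi$ is constant on $GQ$ near $z$. Each point of $\Omega$ near $z$ is joined to $GQ$ by a small arc, and $\Omega$ is dense. This proves Lemma \ref{good}.

\medskip

For $x\in G$ and $\alpha>0$, define the \emph{shadow}
\[ \Sh_\alpha(x)=\{y\in Y:\ \rho(x^{-1}y,x^{-1}o)>\alpha\}.\]
By Proposition \ref{Y}(c), for fixed $\alpha$ it lies in a ball about $xo$ whose radius tends to $0$ as $x\to\infty$.

\begin{lemma}\label{shadows}
For $\alpha,\beta>0$ there are a finite set $T(\alpha,\beta)\subset G$ containing $1$ and a number $0<\theta(\alpha,\beta)\leq\min(\alpha,\beta)$ such that the following holds whenever $x'o\in\Sh_\alpha(x)$.
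\begin{enumerate}
\item If $x^{-1}x'\notin T(\alpha,\beta)$, then $\Sh_\beta(x')\subset\Sh_{\alpha/2}(x)$ and $xo\notin\Sh_\beta(x')$.
\item In all cases, $\Sh_\beta(x')\subset\Sh_{\theta(\alpha,\beta)}(x)$.
\end{enumerate}
\end{lemma}

Put $g=x^{-1}x'$ and $\eta=\min(\alpha,\beta)/2$. For $g$ outside a finite set, Proposition \ref{Y}(c) shows that each $y\in Y$ satisfies
\[ \rho(x'^{-1}y,g^{-1}o)\leq\eta\qquad\text{or}\qquad\rho(x^{-1}y,go)\leq\eta .\]
We have $\rho(go,x^{-1}o)>\alpha$, so the first alternative holds for $y=o$. This gives $xo\notin\Sh_\beta(x')$. It also shows that the first alternative fails for $y\in\Sh_\beta(x')$, and then the second one gives $y\in\Sh_{\alpha/2}(x)$. This is (1). For (2), use in addition the uniform continuity of $g^{-1}$ for the finitely many remaining $g$.

\medskip

Define $\sigma_0=1$ and, for $k\geq1$,
\[ \sigma_k=\theta\bigl(\sigma_{k-1},\tfrac1{2k}\bigr),\qquad T_k=T\bigl(\tfrac1k,\sigma_k\bigr).\]
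We call $x\to x'$ a \emph{step of type $k$} if $x'o\in\Sh_{1/k}(x)$ and $x^{-1}x'\notin T_k$.

\begin{lemma}\label{chains}
If $x_0\to x_1\to\dots\to x_n$ is a sequence of $n\geq1$ steps of types at most $k$, then $x_no\in\Sh_{\sigma_k}(x_0)$ and $x_n\neq x_0$.
\end{lemma}

We prove the first assertion by induction on $k$ and then on $n$. Since $\sigma_k\leq\sigma_{k-1}$, we may assume that some step has type $k$. Let $x_i\to x_{i+1}$ be the first such step. Then $x_no\in\Sh_{1/(2k)}(x_i)$. This is clear if $n=i+1$, and otherwise it follows from $x_no\in\Sh_{\sigma_k}(x_{i+1})$ by Lemma \ref{shadows}(1). If $i=0$ we are done. If $i>0$, then $x_io\in\Sh_{\sigma_{k-1}}(x_0)$, and Lemma \ref{shadows}(2) applies.

If $x_n=x_0$, then $n\geq2$, and we can permute the steps cyclically so that the first has the largest type $l$. The first assertion gives $x_0o\in\Sh_{\sigma_l}(x_1)$, contrary to Lemma \ref{shadows}(1). This proves Lemma \ref{chains}.

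\begin{lemma}\label{push}
There is an integer $N$ with the following property. If $x$ is bad for a colouring which is locally constant on $\Sh_{1/N}(x)$, then there is a step $x\to x'$ of type at most $N$ with $x'$ bad.
\end{lemma}

Suppose not, and translate a counterexample for each $N$ by $x^{-1}$. We obtain points $b_N\in Y$ and colourings $\phi_N$, locally constant on $\{y:\rho(y,b_N)>1/N\}$, for which $1$ is bad. Moreover, $g$ is good whenever $g\notin T_k$ and $\rho(go,b_N)>1/k$ for some $k\leq N$. We may assume that $b_N\to b$.

Let $z\in Z\setminus\{b\}$, and fix $k$ with $2/k<\rho(z,b)$. Choose $r<1/k$ so that $B(z,r)$ misses $T_ko$. Lemma \ref{good} applies to $\phi_N$ for large $N$, so these colourings are constant on a fixed neighbourhood of $z$. The same is clearly true for $z\in\Omega\setminus\{b\}$. Hence a subsequence converges pointwise to a locally constant function on $Y\setminus\{b\}$.

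Since $1$ is bad, each $\phi_N$ takes both values at least twice on one of the finitely many sets $\Xi$. So the limit takes both values on some $\Xi\setminus\{b\}$. This contradicts \eqref{insep} and proves Lemma \ref{push}.

\medskip

We can now prove Proposition \ref{lc} for $z\in Z$. Let $\sigma=\theta(\sigma_N,1/N)$. There is $r'<r$ such that $\Sh_\sigma(x_0)\subset B(z,r/2)$ whenever $x_0o\in B(z,r')$. Let $\phi$ be locally constant on $B(z,r)$, and suppose that such an $x_0$ is bad. If $x_n$ is reached from $x_0$ by $n\geq0$ steps of types at most $N$, then $\Sh_{1/N}(x_n)\subset\Sh_\sigma(x_0)$ by Lemmas \ref{chains} and \ref{shadows}(2). So Lemma \ref{push} can be applied indefinitely, and yields bad elements $x_0\to x_1\to\cdots$.

By Lemma \ref{chains}, the points $x_no$ are distinct and lie in $B(z,r/2)$ for $n\geq1$. They accumulate at a point of $Z$ near which $\phi$ is constant, so some $x_n$ is good, a contradiction. Thus every $x$ with $xo\in B(z,r')$ is good. Lemma \ref{good} completes the proof of Proposition \ref{lc}.

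\section{Proof of the main results}\label{end}

The two halves of the argument are joined by the following statement.

\begin{proposition}\label{sep}
Two inequivalent sheets are separated by a point of $Y$.
\end{proposition}

Let $p,p'$ be vertices on the two sheets, and take $\chi_n$ from Lemma \ref{indicator} for the class of the first one. Let $u_n(x)$ be the mean of $\chi_n$ over the star of $x\in V$ in $\Omega$. This function is Dirichlet, since it differs from $\chi_n|_V$ by an element of $\ell^2(V)$. We have $u_n(p)\to1$ and $u_n(p')\to0$. By the Poincar\'e inequality, the sum of $|du_n|^2$ over the edges of $\Omega$ tends to $0$.

Fix $\eps>0$. We apply \eqref{coarea} to $u_n$, once for all edges and once for the edges of $\Omega$, and use the Cauchy--Schwarz inequality. For large $n$ this gives a set $A=\{u_n>s\}$ containing $p$ but not $p'$, such that the support of $\alpha=d1_A$ has finite total length and its edges in $\Omega$ have total length less than $\eps$. Remove from this support a finite set $J$ of edges, \emph{none of them in $\Omega$}, so that the remaining graph has total length less than $2\eps$. Let $P_i$ be the components of the remaining graph, and let $\alpha_i$ be the restriction of $\alpha$ to $P_i$.

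The coboundary $d\alpha_i$ is supported on triangles having an edge in $J$. There are finitely many of these, and none is in $\Omega$. By Lemma \ref{cochains}(3), $d\alpha_i=d\beta_i$ with $\beta_i$ finitely supported and zero on $\Omega$, and we can take $\beta_i=0$ for all but finitely many $i$. Write $\alpha_i-\beta_i=d\phi_i$ with $\phi_i\colon V\to\Zz$. The cocycle $\alpha|_J+\sum_i\beta_i$ vanishes by Lemma \ref{cochains}(2), so $\alpha=\sum_id\phi_i$. Evaluating on a path from $p$ to $p'$, we find $i$ with $\phi_i(p)\neq\phi_i(p')$.

Let $C_\eps$ be the closure of the union of the triangles of $\Omega$ having a vertex in $P_i$. The function $\phi_i$ is constant on the vertices of every other triangle of $\Omega$. By Proposition \ref{Y}(b), it is also constant on the vertices near any point of $Z\setminus C_\eps$. So it defines a locally constant function on $Y\setminus C_\eps$. We let $\psi_\eps$ be the indicator of the set where this function equals $\phi_i(p)$.

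The connected graph $P_i$ has length less than $2\eps$, and all edges have positive length. Hence, along some sequence $\eps\to0$, the sets $C_\eps$ shrink to a point $c\in Z$. By Proposition \ref{lc}, a subsequence of the $\psi_\eps$ converges to a locally constant function on $Y\setminus\{c\}$. It equals $1$ at $p$ and $0$ at $p'$, which proves Proposition \ref{sep}.

\medskip

Now let $U$, $K$ and $F$ be as in section \ref{kleinian}.

\begin{lemma}\label{elementary}
A subgroup of $K$ which fixes a tame point of $Y$ is an elementary Kleinian group.
\end{lemma}

Otherwise it contains a Schottky group $H$ with free generators $a,b$. Let $m$ be a smooth compactly supported probability measure on $U$, and for $u\in W$ and $h\in H$ put $\hat u(h)=m(u\circ h)$. The domain $\Omega(H)$ is connected and contains $F(U)$. Apply the Poincar\'e inequality on a large relatively compact subdomain, whose $H$-translates have bounded overlap. By conformal invariance and \eqref{isom} we get
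\[ \sum_{h\in H}\ \sum_{s\in\{a,b\}}|\hat u(hs)-\hat u(h)|^2\leq C\,\|du\|^2_{L^2(U)} \]
for $u=\varphi\circ F$, and by density for all $u\in W$.

Let $\lambda_n(u)$ be the mean of $\hat u$ over the reduced words of length $n$ beginning with $a$, minus the same mean for $b$. Then $\lambda_n(u)$ is a sum of increments of $\hat u$ along edges of the Cayley tree, with $2\cdot3^k$ edges of weight $\pm3^{-k}$ for each $k<n$. So the functionals $\lambda_n$ are bounded in terms of $\|du\|$, uniformly in $n$.

Let $c$ be the tame fixed point. If $u$ extends continuously to $Y$, then $\hat u(h)\to u(c)$ as $h\to\infty$, so $\lambda_n(u)\to0$. This applies to the $\tilde f$ with $f\in\cF$ and to $C_c^\infty(\Omega)$. These span a dense subspace of $W$, by Lemma \ref{monotone} and the proof of Proposition \ref{hodge}. Hence $\lambda_n\to0$ on all of $W$. But if $\varphi$ equals $1$ on the attracting Schottky disc of $a$ and $0$ on that of $b$, then $\lambda_n(\varphi\circ F)\to1$. This contradiction proves the lemma.

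\begin{theorem}\label{general}
Let $(G,\cS)$ be any oriented $PD_3$ pair, and suppose that $U$ contains a sheet covering a surface of genus at least $2$. Then
\[ M=(\mathbb H^3\cup\Omega(K))/K\]
is the union of a compact manifold $M_0$ and finitely many cusps of rank two. The boundary of $M_0$ consists of $K\backslash U$ and the cusp tori.
\end{theorem}

By Proposition \ref{discrete}, only finitely many directions separate two given sheets. Hence the directions and their complements form a cut system. Let $v$ be the block of a sheet of $U$. By Proposition \ref{sep}, all sheets of $v$ lie in $U$, so its stabilizer $L$ is contained in $K$.

A branch at $v$ is, by maximality, the complement of the direction of $v$ at some cut point. It arises in this way from only finitely many cut points, so a subgroup of finite index in its stabilizer fixes each of them. Different branches arise from different cut points, and cut points are tame. So no non-trivial element fixes two branches, and Lemma \ref{transfer} applies. By Lemma \ref{elementary}, the stabilizer in $L$ of a branch is a torsion-free elementary Kleinian group, hence trivial, $\Zz$ or $\Zz^2$. Only the last contributes to $H_2$, and it gives a multiple of the torus of a rank two cusp of $M$.

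Thus $[\Sigma_v]$ is, in $H_2(K)=H_2(M)$, a combination of the tori of finitely many distinct cusps. Let $M_0$ be obtained by removing disjoint open neighbourhoods of these cusps. It is a connected manifold and a deformation retract of $M$. The components of $\Sigma_v$ are distinct components of $\partial M=K\backslash U$. So a non-zero combination of compact boundary components of $M_0$ is null-homologous. Hence $H_3(M_0,\partial M_0)\neq0$ and $M_0$ is compact. This proves Theorem \ref{general}.

\medskip

Assume finally that the pair is atoroidal. Each cusp group of $K$ then stabilizes a sheet $D$ covering a torus. Being maximal abelian in $K$, it is the full stabilizer of $D$ in $K$. In this way the boundary components of $M_0$ correspond to distinct compact components of $K\backslash\Omega$, with the same fundamental groups. Their sum, with suitable signs, vanishes in $H_2(K)$. By Lemma \ref{degree}, they are all the components of $K\backslash\Omega$.

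In particular, every sheet covering a surface of genus at least $2$ lies in $U$. The union of these sheets is non-empty and $G$-invariant, so $K=G$. The boundary components of $M_0$ therefore correspond bijectively to $\Sigma_1,\dots,\Sigma_m$. Compactness of $M_0$ means that $G$ is geometrically finite, and convex cocompact if there are no tori. The proof of Theorem \ref{main} is complete.

\medskip

To deduce Theorem \ref{haken}, we use that the vertex groups of a splitting of a $PD_3$ group over a $PD_2$ group, together with the incident edge groups, are $PD_3$ pairs \cite[\S8]{BE}. They are oriented, since $\Gamma$ and the surface are. The surface has genus at least $2$, so by Theorem \ref{main} these pairs come from compact irreducible $3$-manifolds. The isomorphism which identifies the edge groups is induced by a homeomorphism of boundary surfaces. Gluing gives a closed Haken manifold with fundamental group $\Gamma$. As $\Gamma$ contains no $\Zz^2$, this manifold is hyperbolic by Thurston's theorem \cite{Th}, which is used only at this point.

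\begin{corollary}\label{carpet}
A torsion-free hyperbolic group whose boundary is a Sierpi\'nski carpet has a subgroup of index at most $2$ which is isomorphic to a convex cocompact Kleinian group.
\end{corollary}

Indeed, Kapovich and Kleiner \cite{KK} show that such a group forms a $PD_3$ pair with representatives of the stabilizers of the peripheral circles. It contains no $\Zz^2$, so Theorem \ref{main} applies to the orientation subgroup with its induced boundary.

\end{document}
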